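# Estimating a high-dimensional signal-to-noise ratio is nearly as hard as learning the signal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the proportion of explained variance $\eta$ in a Gaussian linear model whose design covariance is unknown and well conditioned. We ask whether structural assumptions can make $\eta$ estimable long before the regression vector can be learned. The answer is negative for every symmetric convex model: if $n$ observations suffice to estimate $\eta$ consistently, then $n^{1+o(1)}$ observations suffice to estimate the whole vector. For $k$-sparse vectors we find the exact threshold. When $p\ge n^{1+\varsigma}$ for some $\varsigma>0$, consistent estimation of $\eta$ is possible if and only if $k\log p=o(n)$, as conjectured by Verzelen and Gassiat. We also obtain exact thresholds for all convex models invariant under signed permutations or under rotations of square matrices. Verzelen and Gassiat further conjectured that the rate $k\log(p)/n$ of the square-root Lasso stays optimal for $k\ge\sqrt p$. For $p\ge n^{1+\varsigma}$, we prove this among polynomial-time estimators, under a bipartite planted clique hypothesis.

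## 1 Introduction

### 1.1 Motivations

Heritability studies rest on an attractive idea: a sample too small to locate the genetic effects on a trait may still reveal their total size. The idea is correct when the covariance of the markers is known. In practice this covariance is seldom available, and one hopes to compensate with an assumption on the effects, such as sparsity. This paper determines how much such assumptions can achieve.

We observe $n$ independent pairs $(y_i,\mathbf x_i)$, stacked into $Y\in\mathbb R^n$ and $\mathbf X\in\mathbb R^{n\times p}$, with
$$y_i=\mathbf x_i\beta+\epsilon_i,\qquad \mathbf x_i\sim\mathcal N(0,\Sigma),\qquad \epsilon_i\sim\mathcal N(0,\sigma^2),\tag{1}$$
and $\epsilon_i$ independent of $\mathbf x_i$. The parameters $\beta,\sigma,\Sigma$ are unknown. The signal-to-noise ratio and the proportion of explained variance are
$$\theta=\frac{\beta^T\Sigma\beta}{\sigma^2},\qquad \eta=\frac{\theta}{1+\theta}.$$
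Throughout, $M>1$ is fixed and $\Sigma$ belongs to the set $\Xi[M]$ of covariance matrices with spectrum in $[1/M,M]$.

For known $\Sigma$, about $\sqrt p$ observations suffice to estimate $\eta$, whatever $\beta$ is [10, 17]. Verzelen and Gassiat [17] showed that this fails for unknown $\Sigma$: over $k$-sparse vectors, no estimator is consistent once $k\ge n^{1+\varsigma}$. They suggested that the signal strength might then be almost as hard to estimate as the signal, and closed their Section 4 with two conjectures for $n\le p\le n^2$.

* **(C1)** No consistent estimator of $\eta$ exists for $n/\log p\le k\le n$.
* **(C2)** The rate $k\log(p)/n$ is optimal for $\sqrt p\le k\le n/\log p$.

Kong and Valiant [12] later gave a consistent estimator for $p=n^{1+o(1)}$ that needs no sparsity. The conjectures must therefore be read with $p\ge n^{1+\varsigma}$.

### 1.2 Main results

Our first result turns the suggestion of [17] into a theorem that does not depend on the type of structure. Let $K$ be any symmetric convex set of regression vectors. If the metric entropy of $K$ at some fixed scale exceeds $n^{1+\varsigma}$, then $\eta$ cannot be consistently estimated over $K$ (Theorem 2.3). Metric entropy also governs the estimation of $\beta$, so the two problems need the same number of observations up to a subpolynomial factor. This holds for every $M>1$.

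Our second result removes the subpolynomial factor in the usual models. Theorem 3.1 characterizes all sequences $(n,p,k)$ along which $\eta$ is consistently estimable, and proves (C1). Theorem 3.2 does the same for invariant convex models, including $\ell_q$ balls and Schatten balls with $q\ge1$. In these models, consistency requires either that $\beta$ can be learned or that $p\le n^{1+o(1)}$.

Our third result, Theorem 4.1, proves (C2) for polynomial-time estimators, including the logarithmic factor. It is the only result that uses a hardness hypothesis.

**Table 1.** Optimal risk $\mathbb E(\widehat\eta-\eta)^2$ over $k$-sparse vectors when $n^{1+\varsigma}\le p\le n^{2-\varsigma}$. The constant $c>0$ is arbitrary.

| Sparsity regime | Known $\Sigma$ [17] | Unknown $\Sigma$ |
|---|---|---|
| $k\le p^{1/2-c}$ | $1/n+(k\log p/n)^2$ | the same [17] |
| $\sqrt p\le k\le n/\log p$ | $p/n^2$ | $(k\log p/n)^2$ in polynomial time (Theorem 4.1, conditional) |
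| $k\ge cn/\log p$ | $p/n^2$ | bounded away from $0$ (Theorem 3.1) |

### 1.3 Related work

For unrestricted $\beta$ and unknown $\Sigma$, Kong and Valiant [12] sharpened the lower bound of [17]. They showed that accuracy $\tau$ requires $p^{1-\Theta(1/\log(1/\tau))}$ observations, up to factors depending on $\tau$, and that this many suffice. Theorem 2.3 replaces the dimension in this lower bound by the entropy of an arbitrary symmetric convex model. Lu [13] recently found the minimax rate for linear functionals of a dense $\beta$ when $p/n$ stays in a compact subset of $(1,\infty)$.

For sparse $\beta$, the lower bounds of order $k\log(p)/n$ in [8, 17] compare a mixture with a single distribution and require $k\le p^{1/2-c}$. Beyond $\sqrt p$, such a mixture is exposed by the statistic $\|\mathbf X^TY\|_2$. The dense lower bounds do compare two mixtures, but applying them on a fixed support loses the uncertainty about the support. They do not exclude consistency for $k\le n^{1+o(1)}$. Computational barriers for linear functionals with general loadings are studied by Xie and Huang [18].

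Our priors are a latent-factor version of the moment matching in [17]. We analyze them by a recursion on posterior overlaps. A single step is a form of the planting trick [1]; see [3] for related second moment arguments. The tilting in Lemma 7.4 is analogous to the extraction of a spread family in [2].

The reduction uses Gaussianization [14], cloning and random rotations [6], and design matrices [5, 7]. Its round-by-round conditioning is inspired by the analysis of message passing in [4].

### 1.4 Notations and organization

We write $\|\cdot\|$ for the Euclidean norm, $\mathbb B$ for its unit ball, and $\|\cdot\|_F$, $\|\cdot\|_{op}$ for the Frobenius and operator norms. For $K\subset\mathbb B$, the entropy $H(K,\varepsilon)$ is the logarithm of the largest number of points of $K$ at mutual distances at least $\varepsilon$. Constants $c,C$ may depend on $M$ and on other fixed parameters. In asymptotic statements $n\to\infty$, while $p$, $k$ and $K$ depend on $n$. We set
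$$\varrho_n=\frac{\log(1\vee p/n)}{\log n}.$$

Sections 2 to 4 present the three results, and Section 5 discusses them. The proofs occupy Sections 6 to 8.

## 2 Minimax estimation over an arbitrary convex model

For $K\subset\mathbb B$, define
$$R^*(K,M)=\inf_{\widehat\eta}\ \sup_{\beta\in K,\ \sigma^2\in[1/2,1],\ \Sigma\in\Xi[M]}\mathbb E(\widehat\eta-\eta)^2 .$$

### 2.1 Two upper bounds

The first way to estimate $\eta$ is to learn $\beta$. The following bound is standard.

**Proposition 2.1.** *For every $K\subset\mathbb B$ and $\varepsilon\in(0,1]$, there are estimators such that, uniformly over the above parameters,*
$$\mathbb E(\widehat\eta-\eta)^2+\mathbb E\|\widehat\beta-\beta\|^4\le C\Big[\varepsilon^4+\frac{1+H(K,\varepsilon)}{n}\Big].$$

**Remark 2.1.** For symmetric convex $K$, the vector $\beta$ is uniformly consistently estimable if and only if $H(K,\varepsilon)=o(n)$ for every $\varepsilon>0$. For necessity, suppose $H(K,\varepsilon)\ge cn$ with $c\le1$. Multiply a packing by $\sqrt c/2$ and take $\Sigma=I$, $\sigma=1$. The Kullback–Leibler divergences are at most $cn/2$, and Fano's lemma applies.

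The second way is to approximate $\Sigma^{-1}$ by polynomials in $\Sigma$. It is due to Kong and Valiant [12]. We include a short proof of the form we need.

**Proposition 2.2.** *If $\varrho_n\to0$, some estimator of $\eta$ is consistent uniformly over $\beta\in\mathbb R^p$, $\sigma>0$ and $\Sigma\in\Xi[M]$.*

### 2.2 Minimax lower bound

**Theorem 2.3.** *For every $M>1$ there is $A>1$ with the following property. Let $K\subset\mathbb B$ be symmetric and convex, let $\varepsilon\in(0,1]$, and let $m,n\ge1$ be integers. If*
$$\varepsilon^2H(K,\varepsilon)\ge A^m n^{1+1/m},$$
*then $R^*(K,M)\ge\varepsilon^4A^{-m}$.*

**Corollary 2.4.** *Over any sequence of symmetric convex models $K\subset\mathbb B$, if $\eta$ is uniformly consistently estimable from $n$ observations, then $\beta$ is uniformly consistently estimable from $n^{1+o(1)}$ observations.*

Indeed, consistency forces $H(K,\varepsilon)\le n^{1+o(1)}$ for each fixed $\varepsilon$, hence also for some $\varepsilon_n\to0$, and Proposition 2.1 applies. The $o(1)$ cannot be removed, as shown by Proposition 2.2 with $K=\mathbb B$ and $p=\lceil n\log n\rceil$.

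**Remark 2.2.** Convexity is used only to form short sums. For an arbitrary $K\subset\mathbb B$, the same bound holds over the combinations $\sum_{j\le 2m}c_j\beta_j$ with $\beta_j\in K$ and $\sum_j|c_j|\le1$.

Here is the idea of the proof. We connect the response to the design through a chain
$$Y=g_0\ -\ v_1\ -\ g_1\ -\ v_2\ -\ \cdots\ -\ v_m\ -\ g_m .$$
The $g_j\in\mathbb R^n$ are Gaussian factors, the $v_j\in\mathbb R^p$ are random directions taken from the model, and each link adds a rank-one term to $\mathbf X$.

Deleting the last link changes $\eta$ by a positive constant depending on $m$. To notice the deletion, an estimator has to carry information from $Y$ along the chain. Each pair of links multiplies this information by about $n/H(K,\varepsilon)$. When the entropy exceeds $n^{1+\varsigma}$, a chain of bounded length leaves a vanishing amount.

## 3 Exact consistency thresholds

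### 3.1 Sparse models

Let $\overline R^*[k,M]$ be the minimax risk over all $k$-sparse $\beta$, all $\sigma>0$ and all $\Sigma\in\Xi[M]$. We use two results of [17].

By their Proposition 2.3, when $p\ge n$ the estimator based on the square-root Lasso [15] has maximal risk at most
$$C\Big[\frac1n+\Big(\frac{k\log p}{n}\Big)^2\Big].\tag{2}$$
Their restriction $k\log p\le cn$ is immaterial here, since the estimator lies in $[0,1]$. By their Proposition 2.4,
$$\overline R^*[k,M]\ge c\Big[\frac1n+\Big(\frac kn\log\big(1+\frac p{k^2}\big)\Big)^2\wedge1\Big].\tag{3}$$

**Theorem 3.1.** *Let $1\le k\le p$. For every $M>1$,*
$$\overline R^*[k,M]\to0\quad\Longleftrightarrow\quad \frac{k\log p}{n}\wedge\varrho_n\to0 .$$
*If $\liminf\varrho_n>0$ and $k\log(p)/n\to\infty$, then*
$$\lim_{M\to\infty}\ \liminf_{n\to\infty}\ \overline R^*[k,M]=\frac14 .$$

The value $1/4$ is the maximal risk of the constant estimator $1/2$. Above the threshold and for large $M$, the data are thus almost useless in the worst case. This occurs even when $p=n^{1.01}$, where a known covariance would allow a nearly parametric rate.

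### 3.2 Invariant models

Call $K\subset\mathbb R^p$ *invariant* in either of two cases:

* $K$ is stable under permutations and sign changes of the coordinates;
* $p=d^2$ and $K$, seen as a set of $d\times d$ matrices, is stable under left and right multiplication by orthogonal matrices.

**Theorem 3.2.** *Let $K\subset\mathbb B$ be convex and invariant. For every $M>1$,*
$$R^*(K,M)\to0\quad\Longleftrightarrow\quad \frac{H(K,\varepsilon)}{n}\wedge\varrho_n\to0\ \text{ for every }\varepsilon>0 .$$
*In particular, when $p\ge n^{1+\varsigma}$, $\eta$ is consistently estimable if and only if $\beta$ is.*

## 4 Optimal rates in polynomial time

Consider a bipartite graph with $n_1$ left vertices and $n_2=k_2q$ right vertices, the latter divided into $k_2$ known parts of size $q$. Under the null, the edges are independent fair coins. Under the alternative, we add all edges between a uniform set of $k_1$ left vertices and a set containing one uniform vertex from each right part.

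**Hypothesis (BPC).** *Along any sequence with $\log n_1\asymp\log n_2\to\infty$, $k_1=o(\sqrt{n_1})$ and $k_2=o(\sqrt{n_2})$, no randomized polynomial-time test has both error probabilities tending to zero.*

This is the partite bipartite planted clique conjecture ($k$-BPC) of Brennan and Bresler [5]. As is customary for such reductions, algorithms may use real arithmetic and sample from explicit one-dimensional laws.

**Theorem 4.1.** *Assume (BPC). Fix $M>1$ and $\varsigma>0$, and let $p\ge n^{1+\varsigma}$ and $1\le k\le n/\log p$. Every randomized polynomial-time estimator satisfies*
$$\liminf_{n\to\infty}\ \frac{\sup\mathbb E(\widehat\eta-\eta)^2}{1/n+(k\log p/n)^2}>0,$$
*where the supremum is over $k$-sparse $\beta$, $\sigma>0$ and $\Sigma\in\Xi[M]$.*

Combine this with (2) and Theorem 3.1. Under (BPC), the square-root Lasso is rate optimal among efficient estimators at every sparsity level, as soon as $p\ge n^{1+\varsigma}$.

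## 5 Discussion and extensions

### 5.1 Other targets

Our priors satisfy $\operatorname{Var}(y_1)=1$, so $\sigma^2=1-\eta$. The lower bounds proved with them therefore apply to the noise level and to the signal strength.

They also apply to a single coefficient. Add the covariate $z_i=ay_i+\zeta_i$, where the $\zeta_i$ are independent standard normal variables and $a$ is the small constant in (4) below. The enlarged covariance has spectrum in $[1,1+7a^2]$, and the sparsity increases by one. The coefficient of the new covariate is $a\sigma^2/(1+a^2\sigma^2)$, a bi-Lipschitz function of $\eta$. In particular, when $p\ge n^{1+\varsigma}$, $k\ge2$ and $k\log p\ge cn$, not even one prescribed coefficient is consistently estimable.

### 5.2 Limits of the results

Theorem 4.1 makes no claim about estimators with unlimited computing time, so it does not prove (C2) in the minimax sense. For convex models without invariance, we determine the consistency threshold only up to a factor $n^{o(1)}$.

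## 6 Proofs of the upper bounds

### 6.1 Proof of Proposition 2.1

Let $T$ consist of $0$ and a maximal $\varepsilon$-separated subset of $K$. Put
$$L(b)=\sigma^2+\|\Sigma^{1/2}(b-\beta)\|^2,\qquad \widehat L(b)=\|Y-\mathbf Xb\|^2/n .$$
Each $n\widehat L(b)/L(b)$ is $\chi^2_n$. By a union bound, $\zeta=\max_T|\widehat L/L-1|$ satisfies $\mathbb E(\zeta^2\wedge1)\le C(1+H(K,\varepsilon))/n$.

Let $\widehat\beta$ minimize $\widehat L$ on $T$, and set $\widehat\eta=1-\widehat L(\widehat\beta)/\widehat L(0)$. We have $\sigma^2\le\min_TL\le\sigma^2+M\varepsilon^2$. Hence, when $\zeta\le1/2$, both $|\widehat\eta-\eta|$ and $\|\widehat\beta-\beta\|^2$ are at most $C(\zeta+\varepsilon^2)$. Both are always bounded. ∎

### 6.2 Proof of Proposition 2.2

The estimator below is invariant under rescaling of $Y$, so assume $\operatorname{Var}(y_1)=1$. With $u=\Sigma\beta$ we have $\eta=u^T\Sigma^{-1}u$ and $\|u\|^2\le M$.

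Fix $j\ge0$ and form $j+2$ disjoint batches of size $n'=\lfloor n/(j+2)\rfloor$. They give independent empirical versions $\widehat u,\widehat u',\widehat\Sigma_1,\dots,\widehat\Sigma_j$ of $u$ and $\Sigma$. Set $z_0=\widehat u$, $z_i=\widehat\Sigma_iz_{i-1}$ and $T_j=\langle\widehat u',z_j\rangle$, so that $\mathbb ET_j=u^T\Sigma^ju$. Gaussian fourth moments give, for fixed $z$,
$$\|\operatorname{Cov}\widehat u\|_{op}\le\frac{2M}{n'},\qquad \|\operatorname{Cov}(\widehat\Sigma_iz)\|_{op}\le\frac{2M^2\|z\|^2}{n'} .$$
By induction, $\mathbb E\|z_i\|^2\le C(1+p/n)^{i+1}$ and $\|\operatorname{Cov}z_i\|_{op}\le C(1+p/n)^i/n$. Thus $\operatorname{Var}T_j\le C(1+p/n)^{j+1}/n\to0$.

Given $\tau>0$, choose a polynomial $\sum_jc_jx^j$ within $\tau/M$ of $1/x$ on $[1/M,M]$. The estimator $n\sum_jc_jT_j/\|Y\|^2$, truncated to $[0,1]$, has maximal risk at most $\tau^2+o(1)$. Let $\tau\to0$ slowly. ∎

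## 7 Proofs of the minimax lower bounds

### 7.1 The chain

Fix $m\ge1$, $a>0$, $t\in(0,1]$ and $v_1,\dots,v_m\in\mathbb R^p$. Let $g_0,\dots,g_m\in\mathbb R^n$ and $Z\in\mathbb R^{n\times p}$ have independent standard normal entries. For $h\in\{0,1\}$, set $Y=g_0$ and
$$\mathbf X=Z+a\Big[t\,g_0v_1^T+\sum_{j=1}^{m-1}g_j(v_j+v_{j+1})^T+h\,g_mv_m^T\Big].\tag{4}$$
The rows of $(Y,\mathbf X)$ are independent and share a centered Gaussian law, so they follow (1) for some $(\beta,\sigma,\Sigma)$. Write
$$V=(v_1,\dots,v_m),\qquad G=V^TV,\qquad \xi=\|G-I\|_F,\qquad \Delta=t^2(a^2/2)^{2m}.$$

**Lemma 7.1.** *There are numbers $\bar\eta_h=\bar\theta_h/(1+\bar\theta_h)$, depending only on $(m,a,t)$, such that the following hold.*

1. *If $\xi\le1/5$, then $\beta\in\operatorname{span}(v_j)$, $I\preceq\Sigma\preceq(1+6a^2)I$ and $|\eta-\bar\eta_h|\le a^2t^2\xi$.*
2. *$\bar\theta_0\ge a^2t^2/m$ and $\bar\theta_1\le mt^2$.*
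3. *If $a^2\le1/16$, then $\bar\eta_0-\bar\eta_1\ge\Delta$. If also $\xi\le(a^2/2)^{2m}$, then $|\eta-\bar\eta_h|\le\Delta/16$, $\sigma^2\in[1/2,1]$, and $\beta=Vc$ with $\|c\|_1\le t$.*

*Proof.* Let $B_1$ be the $m\times m$ matrix with ones on the diagonal and subdiagonal and zeros elsewhere. Let $B_0$ be $B_1$ with its last column set to zero. Then $\Sigma=\Gamma+uu^T$, where $u=at\,v_1$ is the covariance between the covariates and the response, and $\Gamma=I+a^2VB_hB_h^TV^T$.

The Sherman–Morrison formula gives $\theta=u^T\Gamma^{-1}u$, $\beta=\Gamma^{-1}u/(1+\theta)$ and $\sigma^2=1/(1+\theta)$. Since $\Gamma V=V(I+a^2B_hB_h^TG)$,
$$\beta=\frac{at}{1+\theta}V(I+a^2B_hB_h^TG)^{-1}e_1,\qquad \theta=a^2t^2\big[(G^{-1}+a^2B_hB_h^T)^{-1}\big]_{11}.\tag{5}$$

Define $J_h=I+a^2B_hB_h^T$ and $\bar\theta_h=a^2t^2[J_h^{-1}]_{11}\le a^2t^2$. The matrix $G^{-1}+a^2B_hB_h^T$ lies between $J_h/(1+\xi)$ and $J_h/(1-\xi)$, so $|\theta-\bar\theta_h|\le\xi\bar\theta_h$. Also $\|\Sigma-I\|_{op}\le5a^2(1+\xi)$. This proves 1.

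The unit vector $((-1)^j/\sqrt m)_j$ is in the kernel of $B_0^T$, so $[J_0^{-1}]_{11}\ge1/m$. Moreover $\bar\theta_1\le t^2\|B_1^{-1}e_1\|^2=mt^2$. This proves 2.

The matrices $J_h$ are tridiagonal with off-diagonal entries $a^2$, so $[J_h^{-1}]_{1m}=(-a^2)^{m-1}/\det J_h$. As $J_1-J_0=a^2e_me_m^T$,
$$\bar\theta_0-\bar\theta_1=a^4t^2[J_0^{-1}]_{1m}[J_1^{-1}]_{m1}=\frac{t^2a^{4m}}{\det J_0\det J_1}.$$
For $a^2\le1/16$, Hadamard's inequality gives $\det J_h\le(9/8)^m$. Hence $\bar\eta_0-\bar\eta_1\ge t^2a^{4m}(9/8)^{-2m-2}\ge\Delta$.

Finally, let $\xi\le(a^2/2)^{2m}$. The claims on $\eta$ and $\sigma^2$ follow from the bounds on $\theta$. The $\ell_1$ operator norm of $a^2B_hB_h^TG$ is at most $4a^2(1+\sqrt m\,\xi)\le1/2$, so (5) gives $\|c\|_1\le2at\le t$. ∎

### 7.2 The last link cannot be detected

Call a random unit vector $v$ *$(N,\Lambda)$-diffuse* if, for an independent copy $v'$,
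$$\mathbb E\,e^{\lambda\langle v,v'\rangle}\le e^{\lambda^2/(2N)}\qquad\text{for all }|\lambda|\le\Lambda .$$
This implies $\mathbb E\langle v,v'\rangle^2\le1/N$. A uniform unit vector of $\mathbb R^n$ is $(n,\infty)$-diffuse. Let $\mathbf P_h$ be the law of $(Y,\mathbf X)$ in (4) when $v_1,\dots,v_m$ are independent copies of $v$.

**Proposition 7.2.** *Let $v$ be $(N,\Lambda)$-diffuse, and put $\kappa=8ma^2$ and $\delta=2\kappa^2n/N$. If $\delta\le1/16$ and $\Lambda\ge32(\kappa\vee\kappa^2)n$, then*
$$\|\mathbf P_0-\mathbf P_1\|_{TV}\le(m+1)e^{-n/2}+\big(10\delta+5/\Lambda+n\delta^m\big)^{1/2}.$$

*Proof.* **Step 1: separating the links.** Reveal the norms $\|g_j\|$ and condition on them. They are all at most $2\sqrt n$, except with probability at most $(m+1)e^{-n/2}$. The unit vectors $u_{2j}=g_j/\|g_j\|$ and $u_{2j-1}=v_j$ remain independent.

For one vector in $\mathbb R^n$ and one in $\mathbb R^p$, in either order, write $[\cdot,\cdot]$ for their $n\times p$ outer product. We can realize $\mathbf X$ as $(2m)^{-1/2}\sum_{l=1}^{2m}X_l$, where
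$$X_l=\sqrt{s_l}\,[u_{l-1},u_l]+Z_l,\qquad 0\le s_l\le\kappa n,$$
and the $Z_l$ are independent standard Gaussian matrices. When $h=0$, $s_{2m}$ is replaced by zero. Put $D_l=(u_0,X_1,\dots,X_l)$. It suffices to compare the two laws of $D_{2m}$.

**Step 2: an inequality for overlaps.** For $l<2m$, let $\mu_l$ be the law of $u_l$ given $D_l$. Let $Q_l$ be the inner product of two conditionally independent draws from $\mu_l$, so that $Q_0=1$. Let $W_l$ be the inner product of two independent draws from the prior of $u_l$, independent of everything else. We claim that, for $f\ge0$ and $1\le l<2m$,
$$\big(\mathbb Ef(Q_l)\big)^2\le\mathbb E\big[f(W_l)^2e^{s_lQ_{l-1}W_l}\big].\tag{6}$$

Condition on $D_{l-1}$. The law $\nu$ of $(u_{l-1},u_l)$ is then the product of $\mu_{l-1}$ and the prior of $u_l$. Let $L(u,w)$ be the likelihood ratio of $X_l$ against pure noise when this pair equals $(u,w)$. Put $\bar L=\int L\,d\nu$, and let $\mathbb E_*$ denote expectation under pure noise. Bayes' formula and the Cauchy–Schwarz inequality give
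$$\mathbb E[f(Q_l)\mid D_{l-1}]=\mathbb E_*\Big[\frac1{\bar L}\iint f(\langle w,w'\rangle)LL'\,d\nu\,d\nu\Big]\le\mathbb E_*\Big[\Big(\iint f(\langle w,w'\rangle)^2LL'\,d\nu\,d\nu\Big)^{1/2}\Big],$$
where $L'=L(u',w')$. Since $\mathbb E_*LL'=\exp(s_l\langle u,u'\rangle\langle w,w'\rangle)$, averaging over $D_{l-1}$ and applying Jensen's inequality proves (6).

**Step 3: the recursion.** Put $b=2\kappa^2n=\delta N$ and
$$\phi_j=\log\mathbb E\,e^{bQ_{2j-1}^2},\qquad \psi_j=\log\mathbb E\,e^{nQ_{2j}^2/8}.$$

First take $l=2j$. We have $s_lQW\le nW^2/8+bQ^2$. As $W_l$ is sub-Gaussian with variance proxy $1/n$, we have $\mathbb Ee^{3nW_l^2/8}\le2$. Thus (6) yields
$$2\psi_j\le1+\phi_j.\tag{7}$$
This also holds for $j=0$ if we set $\phi_0=n$.

Now take $l=2j-1$. By (6) and Cauchy–Schwarz,
$$4\phi_j\le\log\mathbb Ee^{4bW_l^2}+\log\mathbb Ee^{2s_lQ_{l-1}W_l}.\tag{8}$$
Since $2s_l|Q_{l-1}|\le\Lambda$, the last term is at most $\log\mathbb Ee^{\delta nQ_{l-1}^2}$. By Jensen's inequality and $8\delta\le1$, this is at most $8\delta\psi_{j-1}$.

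For the other term, Chernoff's bound gives $\mathbb P(|W_l|>x)\le2e^{-Nx^2/2}+2e^{-\Lambda x/2}$. We have $|W_l|\le1$ and $4b\le(N\wedge\Lambda)/4$, so
$$\mathbb Ee^{4bW_l^2}-1\le16b\int_0^1x\big(e^{-Nx^2/4}+e^{-\Lambda x/4}\big)dx\le\frac{32b}{N}+\frac{256b}{\Lambda^2}\le32\delta+\frac{16}\Lambda .$$
Combining this with (7) and (8) gives $\phi_j\le9\delta+4/\Lambda+\delta\phi_{j-1}$. Therefore
$$\phi_m\le10\delta+5/\Lambda+n\delta^m .$$

**Step 4: the last link.** The law of $D_{2m-1}$ does not depend on $h$. The $\chi^2$ divergence of the law of $D_{2m}$ under $h=1$ from its law under $h=0$ thus satisfies
$$1+\chi^2=\mathbb Ee^{s_{2m}Q_{2m-1}W_{2m}}\le\mathbb Ee^{bQ_{2m-1}^2/4}\le e^{\phi_m},$$
where $W_{2m}$ is the prior overlap of $u_{2m}$. The Kullback–Leibler divergence is at most $\log(1+\chi^2)$, and Pinsker's inequality concludes. ∎

Set $a_M^2=\frac1{16}\wedge\frac{M-1}6$.

**Lemma 7.3.** *Let $v$ be $(N,\Lambda)$-diffuse, and suppose that $K$ almost surely contains every $Vc$ with $\|c\|_1\le t$.*

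1. *If $a\le a_M$, $\|\mathbf P_0-\mathbf P_1\|_{TV}\le1/4$ and $N\ge8m^2(2/a^2)^{4m}$, then $R^*(K,M)\ge\Delta^2/64$.*
2. *If $m,t$ are fixed, $\liminf\Lambda/n>0$ and $n(n/N)^m\to0$, then $\liminf R^*(K,M)>0$.*

*Proof.* Since $\mathbb E\xi^2\le m^2/N$, the event $\xi\le(a^2/2)^{2m}$ has probability at least $7/8$. On this event the parameters are admissible, by Lemma 7.1.

Guess $h$ by comparing $\widehat\eta$ with $(\bar\eta_0+\bar\eta_1)/2$. The two error probabilities sum to at least $3/4$. After intersection with the above event they sum to at least $1/2$, and each such error forces $|\widehat\eta-\eta|\ge\Delta/4$. This proves 1.

For 2, fix $a\le a_M$ so small that $\Lambda\ge32(\kappa\vee\kappa^2)n$ for large $n$. Proposition 7.2 shows that the total variation distance tends to zero, so 1 applies. ∎

### 7.3 Three diffuse priors

**Lemma 7.4.** *Let $K\subset\mathbb B$ be symmetric and convex, with $H=H(K,\varepsilon)\ge2$. There is an $(\varepsilon^2H/16,\infty)$-diffuse vector $v$ such that $\varepsilon v/2\in K$.*

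*Proof.* Take an $\varepsilon$-separated set $T\subset K$ of size $e^H$, and put $\Phi(x)=\log\sum_{w\in T}e^{\langle x,w\rangle}$. Let $x_*$ maximize $\Phi(x)-2\|x\|^2/H$. Let $\nu$ be the law on $T$ with weights proportional to $e^{\langle x_*,w\rangle}$, and let $\bar w$ be its mean.

Stationarity gives $x_*=H\bar w/4$. Hence $\|x_*\|\le H/4$, and every atom of $\nu$ has mass at most $e^{-H/2}\le1/2$. Global maximality gives, for every $z$,
$$\log\mathbb E_\nu e^{\langle z,w-\bar w\rangle}=\Phi(x_*+z)-\Phi(x_*)-\langle z,\bar w\rangle\le2\|z\|^2/H .$$

Draw $w,w'$ independently from $\nu$. Let $v$ have the law of $(w-w')/\|w-w'\|$ given $w\ne w'$, an event of probability at least $1/2$. Then $v$ is symmetric, $\varepsilon v/2\in K$, and
$$\mathbb Ee^{\langle z,v\rangle}\le1+2\,\mathbb E\Big[\cosh\frac{\langle z,w-w'\rangle}{\varepsilon}-1\Big]\le2e^{4\|z\|^2/(\varepsilon^2H)}-1\le e^{8\|z\|^2/(\varepsilon^2H)} .$$
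Take $z=\lambda v'$. ∎

**Lemma 7.5.** *Let $w\in\mathbb R^p$ be a unit vector.*

1. *For every $0<N<p$, a uniformly random signed permutation of $w$ is $\big(N,\log(p/N)/\|w\|_\infty^2\big)$-diffuse.*
2. *If $w$ is a $d\times d$ matrix and $O,O'$ are independent Haar orthogonal matrices, then $OwO'$ is $\big(d^2/18,\ d/(5\|w\|_{op}^2)\big)$-diffuse.*

*Proof.* 1. Averaging over signs, the moment generating function is $\mathbb E\prod_i\cosh(\lambda w_iw_{\pi(i)})$ for a uniform permutation $\pi$. The variables $|w_{\pi(i)}|$ are negatively associated [11], so the expectation of this product of increasing functions is at most the product of the expectations. Using $\cosh x\le1+x^2e^{|x|}/2$, we obtain the bound
$$\exp\Big(\frac{\lambda^2}{2p}e^{|\lambda|\|w\|_\infty^2}\Big).$$

2. The overlap has the law of $\operatorname{tr}(w^TOwO')$. A standard Gaussian $d\times d$ matrix has polar decomposition $Z=O|Z|$ with independent factors, and $\mathbb E|Z|=\omega I$ for some $\omega>0$. We have $\mathbb E\operatorname{tr}|Z|^2=d^2$ and $\mathbb E\operatorname{tr}|Z|^4\le3d^3$, so Hölder's inequality gives $\omega^2\ge d/3$.

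Let $s_i$ be the singular values of $w$. By Jensen's inequality, the moment generating function is at most
$$\mathbb Ee^{\lambda\omega^{-2}\operatorname{tr}(w^TZwZ')}=\prod_{i,j}\big(1-\lambda^2\omega^{-4}s_i^2s_j^2\big)^{-1/2}\le e^{9\lambda^2/d^2}.$$
The last step uses $\lambda^2\omega^{-4}s_i^2s_j^2\le9/25$ in the stated range. ∎

### 7.4 Proof of Theorem 2.3

The minimax risk is non-increasing in the sample size, so we may give the estimator $n'=8mn$ observations. Then $(m+1)e^{-n'/2}\le1/8$.

Take $v$ from Lemma 7.4, $t=\varepsilon/2$ and $a=a_M$. We have $\Lambda=\infty$, $N\ge A^mn^{1+1/m}/16$ and $\kappa\le m/2$. For sample size $n'$, this gives
$$\delta\le64m^3A^{-m}n^{-1/m},\qquad n'\delta^m\le8m\,(64m^3A^{-m})^m .$$
For $A$ large enough, depending only on $M$, Proposition 7.2 bounds the total variation distance by $1/4$ for all $m$, and $N\ge8m^2(2/a^2)^{4m}$. Lemma 7.3 yields
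$$R^*(K,M)\ge2^{-10}\varepsilon^4(a^2/2)^{4m}\ge\varepsilon^4A^{-m},$$
after enlarging $A$ if necessary. ∎

### 7.5 Proof of Theorem 3.1

Suppose that the minimum tends to zero. Every subsequence has a further subsequence along which either $\varrho_n\to0$, or $p\ge n$ and $k\log p=o(n)$. Proposition 2.2 and (2) give consistency.

Otherwise, along a subsequence, $p\ge n^{1+\varsigma}$ and $k\log p\ge cn$ for some $\varsigma,c>0$. We may assume that one of two cases holds throughout.

* If $p\ge n^4$, take $m=1$.
* If $p<n^4$, fix $m>2/\varsigma$. In this case $k\to\infty$.

Apply Lemma 7.5 with $N=\sqrt{np}$ to a unit vector having $\lfloor k/m\rfloor$ equal non-zero entries. Then
$$n(n/N)^m\to0,\qquad \Lambda=\tfrac12\lfloor k/m\rfloor\log(p/n)\ge c'k\log p .$$
Every vector in the span of $v_1,\dots,v_m$ is $k$-sparse. Lemma 7.3, with $t=1$, shows that the risk stays away from zero.

For the last assertion, $\Lambda/n\to\infty$. Hence, for each fixed $a\ge1$ and $t^2=1/a$, Proposition 7.2 gives $\|\mathbf P_0-\mathbf P_1\|_{TV}\to0$. Also $\xi\to0$ in probability. Estimators may be taken in $[0,1]$, and
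$$\tfrac12\big[(x-\bar\eta_0)^2+(x-\bar\eta_1)^2\big]\ge\tfrac14(\bar\eta_0-\bar\eta_1)^2\quad\text{for all }x.$$
Part 1 of Lemma 7.1 thus gives $\liminf\overline R^*[k,1+6a^2]\ge(\bar\eta_0-\bar\eta_1)^2/4$. By part 2, $\bar\theta_0\ge a/m$ and $\bar\theta_1\le m/a$. In both of the above cases, the bound tends to $1/4$ as $a\to\infty$. ∎

### 7.6 Proof of Theorem 3.2

Sufficiency follows from Propositions 2.1 and 2.2 by the same subsequence argument. For necessity, assume along a subsequence that $p\ge n^{1+\varsigma}$ and $H(K,5\varepsilon)\ge cn$.

In the vector case, let $k=\lfloor c'n/\log p\rfloor$. Suppose that every $\beta\in K$ is within $\varepsilon$ of its best $k$-term approximation. Then $K$ is covered by $(3p/\varepsilon)^k$ balls of radius $2\varepsilon$, which contradicts the entropy bound for small $c'$.

So deleting the $k$ largest entries of some $\beta\in K$ leaves a vector $z$ with $\|z\|\ge\varepsilon$ and $\|z\|_\infty^2\le1/(k+1)$. By convexity and sign invariance, $z\in K$. Lemma 7.5, applied to $z/\|z\|$, gives a diffuse vector $v$ with $\varepsilon v\in K$, $N=\sqrt{np}$ and $\Lambda\ge c''n$.

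In the matrix case, let $k=\lfloor c'n/d\rfloor$ and truncate singular values instead. The matrices of rank at most $k$ in $\mathbb B$ have an $\varepsilon$-net of size $(C/\varepsilon)^{4kd}$ [9, Lemma 3.1]. The same argument gives $z\in K$ with $\|z\|_F\ge\varepsilon$ and $\|z\|_{op}^2\le1/(k+1)$. Lemma 7.5 then gives $N=p/18$ and $\Lambda\ge c''n$.

In both cases, apply Lemma 7.3 with $t=\varepsilon$ and $m>2/\varsigma$. ∎

## 8 Proof of the computational lower bound

### 8.1 General arguments

We prove Theorem 4.1 by contradiction, along a subsequence where the ratio tends to zero. Assume $\varsigma\le1$ and put $\alpha=\varsigma/4$. By (3), we may assume $k>p^{1/2-\varsigma/8}$. Then $k\ge n^{1/2+\alpha}$ and $p\le n^3$, so the maximal risk of $\widehat\eta$ is $o\big((k\log n/n)^2\big)$.

Fix $m$ with $(m-1)\alpha>1$, and set
$$r_*=2m-3,\quad \gamma=\frac\alpha{20},\quad a^2=a_M^2\wedge\frac1{8mr_*},\quad p_0=\lfloor n^{1+2\alpha}\rfloor,\quad k_0=\frac{k}{2m},\quad t^2=\frac{\gamma^2k_0\log n}{2n}.$$
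We use (4) with the $v_j$ supported on disjoint blocks of $p_0$ coordinates. Within its block, $v_j$ has independent symmetric entries, equal to $\pm k_0^{-1/2}$ with total probability $\rho=k_0/p_0$ and to zero otherwise. The remaining $p-mp_0$ columns of $\mathbf X$ are pure noise, and we omit them. Write $\mathbf P_h$ for the resulting law.

With probability tending to one, the supports have total size at most $k$, and $\xi\to0$ in probability. Since $\Delta\asymp k\log(n)/n$, Lemma 7.1 shows that thresholding $\widehat\eta$ recovers $h$ from a sample of $\mathbf P_h$ with probability $1-o(1)$.

Both laws $\mathbf P_h$ are easy to distinguish from pure noise, because $Y$ carries information about $v_1$. We therefore split $\mathbf X$ into two parts. The first can be simulated without knowing $h$. The second has a centered signal and will be built from the bipartite graph.

### 8.2 Simulating the visible part

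Put $w_0=tY$, $w_{2j-1}=v_j$ and $w_{2j}=g_j$. Then
$$\mathbf X=aS_h(w)+Z,\qquad S_h(w)=\sum_{l=1}^{2m-1+h}[w_{l-1},w_l].$$

We define a filtration recursively, starting from $\mathcal F_0=\sigma(Y)$. Set $e^{-1}=w$ and
$$e^r=w-\mathbb E[w\mid\mathcal F_r],\qquad d^r=e^{r-1}-e^r .$$
Thus $d^0=(w_0,0,\dots,0)$. For $0\le r<r_*$, obtain $\mathcal F_{r+1}$ by adjoining the $4m$ matrices
$$[d_l^r,w_{l'}]+Z^r_{l,l'},\qquad 0\le l,l'\le 2m,\quad |l-l'|=1,\tag{9}$$
where the $Z^r_{l,l'}$ are fresh standard Gaussian matrices.

As a function of $w$, the likelihood of (9) is a product over $l'$ of factors $\exp(\langle T,w_{l'}\rangle-s\|w_{l'}\|^2/2)$. Here
$$s=\sum_{l=l'\pm1}\|d^r_l\|^2,\qquad T=sw_{l'}+\sqrt s\,\zeta,\tag{10}$$
and $\zeta$ is standard Gaussian given $w$ and $\mathcal F_r$. This has three consequences.

* Given $\mathcal F_r$, all coordinates of $w$ are independent. Each $g_j$, $j\ge1$, is Gaussian with covariance $\tau_jI$ for some $\mathcal F_r$-measurable $\tau_j\le1$.
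* The observations (9) can be sampled, and these conditional laws computed, in polynomial time.
* By induction, $d_l^r=0$ unless $l\le r$ and $l\equiv r\pmod 2$.

**Lemma 8.1.** *With probability tending to one, for every $r\le r_*$, each coordinate of each $v_j$ is non-zero with $\mathcal F_r$-conditional probability at most $\bar\rho=\rho n^{5\gamma}$. Moreover $n\max_l\|d_l^{r_*}\|^2\to0$ in probability.*

*Proof.* There are $O(n^{3/2})$ noise coordinates in (10). With probability tending to one, they are all at most $2\sqrt{\log n}$ in absolute value, and $\|Y\|^2\le2n$. We work on this event and put $x_r=\max_l\|d^r_l\|^2$.

Consider an observation (10) of some $v_j$, and put $\mu^2=s/k_0$. For each coordinate, the log-odds of either non-zero value against zero change by at most
$$\tfrac32\mu^2+2\mu\sqrt{\log n}.\tag{11}$$
In round $0$, only $v_1$ is observed, with $\mu^2\le\gamma^2\log n$. So (11) is at most $4\gamma\log n$, and the probabilities of being non-zero are at most $2\rho n^{4\gamma}$. Hence
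$$x_1\le p_0\bar\rho^2/k_0=O(k_0n^{-1-3\alpha/2}).$$

In an odd round, only Gaussian vectors are updated. The conditional mean of $w_{l'}$ moves by at most $s\|e^r_{l'}\|+\sqrt s\|\zeta\|$, and $\mathbb E\|e^r_{l'}\|^2\le n$. Therefore
$$x_{r+1}\le O_P(n)\,x_r\qquad\text{provided }x_r=O_P(1).\tag{12}$$

In an even round $r\ge2$, only sparse vectors are updated. Suppose that $x_r=O_P(k_0n^{-3\alpha/2})$. By (11), all conditional probabilities are then multiplied by $1+O(\mu\sqrt{\log n})=1+o_P(1)$, uniformly over coordinates. The number of rounds is bounded, so the bound $\bar\rho$ persists. Each coordinate mean moves by $O(\bar\rho\mu\sqrt{\log n/k_0})$, whence
$$x_{r+1}\le O_P\Big(\frac{p_0\bar\rho^2\log n}{k_0^2}\Big)x_r\le O_P(n^{-1-\alpha})\,x_r.\tag{13}$$

Starting from the bound on $x_1$, the conditions for (12) and (13) hold inductively. Since $k_0\le n$, we get $x_{2j-1}=O_P(n^{-j\alpha})$. Take $j=m-1$. ∎

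Let $C^r=\sum_{|l-l'|=1}[d_l^r,e^r_{l'}]$. For $r\le r_*$, the increment $d^r$ vanishes at both ends of the last link. Expanding $e^{r-1}=d^r+e^r$ and telescoping therefore gives, for both values of $h$,
$$S_h(w)=S_h(e^{r_*})+\sum_{r=0}^{r_*}\big(S_0(d^r)+C^r\big).$$

Add all the matrices (9). Subtract the known matrices $[d_l^r,\mathbb E[w_{l'}\mid\mathcal F_r]]$, add $\sum_{r\le r_*}S_0(d^r)$, and multiply by $a$. The result $P$ is $\mathcal F_{r_*}$-measurable, does not depend on $h$, and equals
$$P=a\big(S_h(w)-S_h(e^{r_*})-C^{r_*}\big)+a\sum_{r,l,l'}Z^r_{l,l'} .$$
The last term is independent of $w$, and its entries have variance $4mr_*a^2\le1/2$.

Let $\sigma_*^2=1-4mr_*a^2$, and let $Z'$ be a fresh standard Gaussian matrix. Then $\big(Y,\ P+aS_h(e^{r_*})+aC^{r_*}+\sigma_*Z'\big)$ has law exactly $\mathbf P_h$. By Lemma 8.1, $\|C^{r_*}\|_F\to0$ in probability. Conditioning on everything except $Z'$, we conclude that the law of
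$$\big(Y,\ P+aS_h(e^{r_*})+\sigma_*Z'\big)\tag{14}$$
is within $o(1)$ of $\mathbf P_h$ in total variation.

### 8.3 Generating the centered part from a graph

Take a graph with parameters
$$n_1=mn,\qquad k_1=\lfloor n^{1/2-\alpha/8}\rfloor,\qquad k_2=\lfloor n^{1/2+\alpha/2}\rfloor,\qquad q=\lfloor n^{1/2+\alpha}\rfloor .$$
They satisfy the conditions of (BPC). Denote the planted sets by $I_1$ and $I_2$.

**Gaussianization and cloning.** Let $f_0$ and $f_1$ be the densities of $\mathcal N(0,1)$ and $\mathcal N((\log n)^{-2},1)$, conditioned on $[-\log n,\log n]$. For large $n$ we have $f_1\le2f_0$. Replace each edge by a draw from $f_1$, and each non-edge by a draw from $2f_0-f_1$. Up to $o(1)$ in total variation, the resulting matrix $W$ is standard Gaussian under the null. Under the alternative it has the additional mean $(\log n)^{-2}\mathbf 1_{I_1}\mathbf 1_{I_2}^T$.

Let $\ell=\lceil\log n\rceil$. Draw standard Gaussian matrices $Z_1,\dots,Z_\ell$ with average $\bar Z$, and set $W_i=W/\sqrt\ell+Z_i-\bar Z$. The $W_i$ have independent standard Gaussian noises. Their planted entries have mean $\mu_0=\ell^{-1/2}(\log n)^{-2}$.

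We perform the following run on each $W_i$, with independent auxiliary randomness.

**Step 1.** Sample $Y$ and the observations (9), and compute $P$ and the conditional laws given $\mathcal F_{r_*}$. Abort if the bound $\bar\rho$ of Lemma 8.1 fails. Let $\pi$ be the conditional law of $\sum_je^{r_*}_{2j-1}\in\mathbb R^{mp_0}$. Its coordinates are independent and centered, bounded by $2/\sqrt{k_0}$, with variance at most $n^{5\gamma}/p_0$.

**Step 2.** Divide the $mp_0$ coordinates into $k_2$ groups of nearly equal size, which exceeds $q$. For each group, form a matrix whose $q$ columns are independent draws from the corresponding marginal of $\pi$. Let $F\in\mathbb R^{mp_0\times n_2}$ be block diagonal with these blocks. Since $I_2$ selects one column in each block, $\tilde e=F\mathbf 1_{I_2}$ has law $\pi$.

We bound $\|F\|_{op}$ by the matrix Bernstein inequality [16]. For a $d_1\times d_2$ matrix with independent centered entries, bounded by $b$ and of variance at most $s$, it states that the operator norm exceeds $L$ with probability at most
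$$(d_1+d_2)\exp\Big(-\frac{L^2/2}{(d_1\vee d_2)s+bL/3}\Big).$$
Take $L^2=n^{5\gamma}(\log n)^2/k_2$. For each block the bound is $e^{-c(\log n)^2}$, so $\|F\|_{op}\le L$ with probability $1-o(1)$. Abort otherwise.

Form $W_iF^T/L$ and add independent Gaussian rows with covariance $I-FF^T/L^2$. Under the alternative, this gives $(\mu_0/L)\mathbf 1_{I_1}\tilde e^T$ plus independent standard Gaussian noise.

**Step 3.** Multiply on the left by a Haar orthogonal matrix. Draw $\chi\ge0$ with $\chi^2\sim\chi^2_{mn}$, and put $\lambda=\chi L/(\mu_0\sqrt{k_1})$. We have
$$\lambda^2=O_P\Big(\frac{n^{1+\alpha/4}(\log n)^7}{k_1k_2}\Big)=O_P\big(n^{-\alpha/8}(\log n)^7\big).$$
Abort if $\lambda>1$. Otherwise multiply by $\lambda$ and add independent noise of variance $1-\lambda^2$. Call the result $U$.

Under the null, $U$ is pure noise, independent of Step 1. Under the alternative, up to the $o(1)$ probability of aborting,
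$$U=\tilde g\,\tilde e^T+\text{standard Gaussian noise},$$
where $\tilde g\sim\mathcal N(0,I_{mn})$ and $\tilde e\sim\pi$ are independent given $\mathcal F_{r_*}$.

**Step 4.** Divide $U$ into blocks $U_{j'j}$ of size $n\times p_0$, and draw a fair bit $h$. Form the matrix $E$ whose $j$-th block of columns is
$$a\big(\sqrt{\tau_{j-1}}\,U_{j-1,j}+\sqrt{\tau_j}\,U_{jj}\big).$$
The first term is omitted for $j=1$, and the second is omitted when $j=m$ and $h=0$. Add independent noise to bring the noise variance of each block up to $\sigma_*^2$. This is possible because $2a^2\le1/2\le\sigma_*^2$.

Apply $\widehat\eta$ to $(Y,P+E)$, completed with the omitted noise columns. The run *succeeds* if it was not aborted and the resulting guess equals $h$.

### 8.4 Conclusion

Under the alternative, up to $o(1)$ in total variation, $E$ has the conditional law of $aS_h(e^{r_*})+\sigma_*Z'$ given $\mathcal F_{r_*}$. By (14), each run succeeds with probability $1-o(1)$. By Markov's inequality, at least three quarters of the runs succeed with probability $1-o(1)$.

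Under the null, $E$ is pure noise whatever $h$ is. Up to the Gaussianization error, the runs are independent and each succeeds with probability at most $1/2$. The probability that three quarters of them succeed therefore tends to zero.

Counting successes is thus a polynomial-time test whose two error probabilities tend to zero. This contradicts (BPC). ∎
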